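\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=2.7cm, right=2.7cm, top=2.6cm, bottom=2.6cm]{geometry}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\vf{\varphi}
\def\ep{\varepsilon}
\def\sg{\sigma}
\def\dm{\diamond}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\title[Hedgehogs and periodic orbits]{Hedgehogs and periodic orbits near elliptic fixed points of symplectic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
{\it We study the invariant sets that contain a non-resonant elliptic fixed point of a symplectic map of $\R^{2n}$. Firstly, if a compact neighborhood of the point contains only finitely many periodic orbits, then a compact connected invariant set joins the point to the boundary of that neighborhood. This answers, in every dimension, the question of Fayad and Krikorian on Hamiltonian analogues of P\'erez-Marco's hedgehogs. Secondly, every isolated invariant set containing the point has at least $cT/\log T$ periodic orbits of period at most $T$, for all large $T$. Lastly, we apply the first result to closed characteristics. No twist or Diophantine condition is imposed.}
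\end{abstract}

\maketitle

\section{Introduction and main result}

Let $\Omega\subset\R^{2n}$ be open and star-shaped with respect to the origin, and let $\vf:\Omega\to\R^{2n}$ be a symplectic embedding of class $C^3$ with $\vf(0)=0$. For a compact set $A\subset\Omega$, let $\Inv(A)$ be the set of points whose full orbit is defined and lies in $A$. We call $S=\Inv(A)$ an {\it isolated invariant set} if it lies in the interior of $A$. Let $U$ be an open neighborhood of $0$ with compact closure in $\Omega$. A {\it hedgehog} for $U$ is a compact connected set $K\subset\overline U$ such that
$$0\in K,\qquad \vf(K)=K,\qquad K\cap\partial U\ne\emptyset .$$

Suppose that in a symplectic basis $D\vf(0)$ is a direct sum $R(\theta_1)\dm\cdots\dm R(\theta_n)$ of plane rotations. This elliptic fixed point is {\it non-resonant} if $\theta_1,\dots,\theta_n,2\pi$ are rationally independent. We only need the weaker condition
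\begin{equation}\label{NR}
k_1\theta_1+\cdots+k_n\theta_n\notin2\pi\Z\quad\text{for all integers }k_j\ge0,\text{ not all zero},
\end{equation}
and we then call the fixed point {\it positively non-resonant}.

P\'erez-Marco \cite{PM97} proved that an irrationally indifferent fixed point of a holomorphic map in one variable always has hedgehogs. In their ICM 2018 problem list \cite[Section 4.1]{FK18}, Fayad and Krikorian ask, following P\'erez-Marco, whether a non-resonant elliptic equilibrium of a smooth Hamiltonian flow has a hedgehog when it is isolated from periodic points. For an autonomous Hamiltonian, the Lyapunov center theorem shows that this isolation never occurs. So the content of the question lies in time-periodic Hamiltonians, that is, in symplectic maps, and in closed orbits inside an energy level. These are the cases treated here.

When $n=1$, the question is accessible to the fixed point index methods of Le Calvez and Yoccoz \cite{LCY97} and Franks \cite{F99}. See \cite{HLC26} for recent work on isolated invariant sets of three-dimensional Reeb flows. When $n\ge2$, periodic orbits and invariant tori near the fixed point are provided by the Birkhoff--Lewis theorem \cite{M77} and by KAM theory \cite{EFK13}, under conditions on the Birkhoff normal form. Without such conditions both can be absent near an elliptic fixed point, as the pseudo-rotations of \cite{LRS22} show.

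Floer theory gives invariant sets under global assumptions. Ginzburg and G\"urel \cite{GG18} proved that no fixed point of a pseudo-rotation of ${\bf CP}^n$ is an isolated invariant set. \c{C}ineli, Ginzburg, G\"urel and Mazzucchelli \cite[Theorem B]{CGGM26} proved the analogue for non-degenerate dynamically convex star-shaped hypersurfaces with finitely many simple closed characteristics. Duan and Qi \cite[Theorem 1.6]{DQ26} showed that only the orbit under consideration has to be strongly non-degenerate. In these results the entire system has finitely many periodic orbits, and the proofs use the indices of all of them. A germ provides no such information.

Our first result answers the question of Fayad and Krikorian.

\begin{thm}\label{hedgehog}
Assume that $0$ is a positively non-resonant elliptic fixed point of $\vf$. Let $U$ be an open neighborhood of $0$ with compact closure in $\Omega$, and let $K$ be the connected component of $0$ in $\Inv(\overline U)$. Then $K$ meets $\partial U$, or every neighborhood of $K$ contains infinitely many periodic orbits. In particular, if $\overline U$ contains only finitely many periodic orbits, then $K$ is a hedgehog for $U$.
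\end{thm}

We deduce it from a multiplicity theorem in which isolation takes the place of the twist condition of Birkhoff and Lewis.

\begin{thm}\label{periodic}
Assume that $0$ is a positively non-resonant elliptic fixed point of $\vf$, and let $S$ be any isolated invariant set containing $0$. Then $S$ contains infinitely many periodic orbits. Moreover, there is $c>0$ such that, for all large $T$, at least $cT/\log T$ of them have period at most $T$.
\end{thm}

Here $S$ need not be small, and its other periodic orbits may be degenerate or non-isolated. For closed characteristics, and hence for closed Reeb orbits and closed geodesics, we obtain the following.

\begin{thm}\label{char}
Let $x$ be a simple closed characteristic of a smooth hypersurface in a symplectic manifold. Assume that its linearized Poincar\'e map is symplectically conjugate to $R(\theta_1)\dm\cdots\dm R(\theta_n)\dm H$, where $n\ge1$, the angles satisfy \eqref{NR}, and $H$ is hyperbolic or absent. Then every neighborhood of $x$ contains infinitely many simple closed characteristics, or a compact connected invariant set that properly contains $x$.
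\end{thm}

\begin{rem}
Condition \eqref{NR} cannot be replaced by the irrationality of each $\theta_j/2\pi$, and the second alternative in Theorem \ref{hedgehog} cannot be omitted; see Example \ref{example}. We do not determine exactly which resonances can be allowed.
\end{rem}

The proof starts from the idea used in \cite{DQ26}, which goes back to \cite{GG14,CGGM26}. Isolation gives a lower bound $\sg$ for the crossing energy, and a vanishing theorem gives an upper bound $C$ for the life span of homology classes. Both bounds are uniform in the iteration, and they are compared at iterates selected by index recurrence. As in \cite{DQ26}, we use the freedom to choose the side from which the recurrence occurs.

Two difficulties arise. We know nothing about the periodic orbits outside $S$, and $\sg$ may be far smaller than the displacement energy of $S$. We overcome both with a product of Chas--Sullivan type. At the selected iterates the fixed point has non-zero powers, by an index criterion of the kind found in \cite{GH09,CGG20}. The main new step is Proposition \ref{key}: after a small perturbation away from $S$, a bounded power of this class annihilates every action window of length $\sg$ that contains no orbit of $S$. Applying it $2C/\sg$ times bridges the gap between $\sg$ and $C$. We work with generating functions, so that all arguments are finite dimensional.

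\section{Homology of the discrete action functional}

In this section $S\ni0$ is an isolated invariant set. Homology is singular homology with coefficients in $\Z/2\Z$.

\subsection{Generating functions and filtered homology}
The isotopy $\vf(tz)/t$ joins $\vf$ to a linear symplectic map, which can be joined to the identity. Cut off the generating Hamiltonian, as in \cite{EH89}. Without changing $\vf$ near $S$, we may then assume that it is a compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ of class $C^1$.

Following Chaperon \cite{C84}, write $\vf=g_m\circ\cdots\circ g_1$, where the $g_j$ are compactly supported and $C^1$-close to the identity. Then
$$g_j(x,y)=(X,Y)\iff X=x-\partial_1f_{2j}(y,X),\quad Y=y+\partial_2f_{2j}(y,X),$$
with compactly supported $C^2$ functions $f_{2j}$ satisfying $\|D^2f_{2j}\|\le1/4$. Put $p=2m$, let $f_i=0$ for odd $i$, and extend by $f_{i+p}=f_i$. Let $E_k=(\R^n)^{kp}$ be the Euclidean space of $kp$-periodic sequences $u=(u_i)_{i\in\Z}$ in $\R^n$. Define
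\begin{equation}\label{action}
F_k(u)=\sum_{i=1}^{kp}\Big((-1)^i\langle u_{i-1},u_i\rangle+f_i(u_{i-1},u_i)\Big),\qquad z_j(u)=(u_{jp},u_{jp+1}).
\end{equation}
We call $(u_{i-1},u_i)$ the $i$-th {\it pair} of $u$. The pairs $z_j(u)$, those with $i\equiv1\bmod p$, are called {\it marked}. We have
\begin{equation}\label{gradient}
\partial_{u_i}F_k=(-1)^i(u_{i-1}-u_{i+1})+\partial_2f_i(u_{i-1},u_i)+\partial_1f_{i+1}(u_i,u_{i+1}).
\end{equation}
Hence $z_0$ identifies the critical points of $F_k$ with the fixed points of $\vf^k$. Since the $g_j$ are Lipschitz, there is also a constant $c_1$, independent of $k$, such that
\begin{equation}\label{pseudo}
|z_{j+1}(u)-\vf(z_j(u))|\le c_1\max_i|\partial_{u_i}F_k(u)| .
\end{equation}

Let $o_k$ be the critical point corresponding to $0$. Add to $f_2$ a compactly supported function which is constant on a large ball and whose second derivative has norm at most $1/4$. This does not change $\vf$ near $S$, and it allows us to arrange that $F_k(o_k)=k$. If $u$ corresponds to a fixed point $z$ of $\vf^k$, we call
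$$\mathcal A_k(z)=F_k(u)-k$$
the {\it action} of $z$. Thus $\mathcal A_k(0)=0$ and $\mathcal A_{lk}(z)=l\mathcal A_k(z)$.

Let $V_s$ be the closed $s$-neighborhood of $S$, and fix $r>0$ with $\Inv(V_{6r})=S$. Fix a smooth function $\chi:\R^{2n}\to[0,1]$ equal to $0$ on $V_{2r}$ and to $1$ outside $V_{4r}$. For $\ep\ge0$ set
$$\rho(u)=\max_j\dist(z_j(u),S),\qquad F_{k,\ep}(u)=F_k(u)-\ep\sum_{j=1}^k\chi(z_j(u))-k(1+\eta).$$
The function $\rho$ is $1$-Lipschitz. The constant $\eta>0$ only serves to put $o_k$ at the slightly negative level $-k\eta$. It will be chosen last, and no constant in this section depends on it.

We always take $\ep$ so small that $\ep\|D^2\chi\|\le1/2$. Then $F_{k,\ep}+k(1+\eta+\ep)$ is again of the form \eqref{action}, with $f_i=\ep(1-\chi)$ on the marked pairs. All these $f_i$ satisfy $\|D^2f_i\|\le1/2$ and are supported in a fixed open ball about $0$, whose radius we denote by $R_0$.

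For a function $F$ and $a<b$, write
$$H^{(a,b)}(F)=H_*(\{F<b\},\{F<a\}).$$
A class is {\it carried by} an open set $G$ if it comes from $H_*(G\cap\{F<b\},G\cap\{F<a\})$. By excision, this means that it has a representative in $(G\cap\{F<b\})\cup\{F<a\}$. A class is {\it inner} if it is carried by $\{\rho<2r\}$. All gradients below are globally Lipschitz, so their flows are complete.

\subsection{Crossing energy and vanishing}
The next two lemmas are discrete counterparts of Theorems 4.1 and 4.3 of \cite{CGGM26}. The second uses a displacement argument, cf.\ \cite{V92}.

\begin{lem}\label{crossing}
There are $e_0,\ep_0>0$ such that the following hold for all $k\in\N$ and $0\le\ep\le\ep_0$.

{\rm(i)} If $r\le\rho(u)\le6r$, then $|\nabla F_{k,\ep}(u)|\ge e_0$. Hence $F_{k,\ep}$ drops by at least $re_0$ along any negative gradient trajectory on which $\rho$ crosses a subinterval of $[r,6r]$ of length $r$.

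{\rm(ii)} Each critical point of $F_{k,\ep}$ with $\rho\le6r$ corresponds to a fixed point $z\in S$ of $\vf^k$, and its critical value is $\mathcal A_k(z)-k\eta$.

{\rm(iii)} If $[a,b]$ contains none of these values, then $|\nabla F_{k,\ep}|$ is bounded away from zero on $\{\rho\le6r,\ a\le F_{k,\ep}\le b\}$.
\end{lem}

\begin{proof}
If (i) fails, there is a sequence of triples $(k,\ep,u)$ with $\ep\to0$, $\nabla F_{k,\ep}(u)\to0$ and $r\le\rho(u)\le6r$. Shift each $u$ so that $\dist(z_0(u),S)\ge r$. By \eqref{pseudo} and a diagonal argument, a subsequence of the sequences $(z_j(u))_{j\in\Z}$ converges termwise to a full orbit in $V_{6r}$. This orbit is not contained in $S$, a contradiction. The estimate on the drop follows because $\rho$ is $1$-Lipschitz.

By (i), a critical point with $\rho\le6r$ has $\rho<r$. So $\chi$ vanishes near its marked pairs, and they form a periodic orbit in $V_r$. This gives (ii). By \eqref{gradient}, the set $\{\rho\le6r,\ |\nabla F_{k,\ep}|\le1\}$ is compact. This gives (iii).
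\end{proof}

\begin{lem}\label{vanishing}
There is $C>0$ such that the natural map
$$H^{(a,b)}(F_{k,\ep})\to H^{(a+C,b+C)}(F_{k,\ep})$$
is zero whenever $k\in\N$, $0\le\ep\le\ep_0$ and $-k<a<b$.
\end{lem}

\begin{proof}
Choose a smooth compactly supported function $g:\R^n\to\R$ with $|\nabla g|>3R_0$ on the closed ball of radius $R_0$. Let $C=2\max|g|$ and $\tilde F(u)=F_{k,\ep}(u)+g(u_0)$. The map factors through $H^{(a+C/2,b+C/2)}(\tilde F)$. This group vanishes if $|\nabla\tilde F|$ is bounded away from zero between the two levels. So it suffices to show that $\limsup\tilde F\le-k+C/2$ along every sequence with $\nabla\tilde F\to0$.

First let $u$ be a critical point, and let $1\le i\le kp-1$. Suppose that one of the two pairs containing $u_i$ has norm at least $R_0$. By \eqref{gradient} and $\|D^2f_i\|\le1/2$, the equation $\partial_{u_i}\tilde F=0$ determines the other pair uniquely, and its solution is $u_{i+1}=u_{i-1}$. Therefore either all pairs have norm less than $R_0$, or none has.

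In the first case, since $|\nabla f_i|\le R_0/2$, the equation $\partial_{u_0}\tilde F=0$ gives $|\nabla g(u_0)|\le3R_0$. This is impossible. In the second case $u$ is $2$-periodic, the quadratic part of \eqref{action} vanishes, and $\tilde F(u)=g(u_0)-k(1+\eta+\ep)\le-k+C/2$. This settles bounded sequences.

Now suppose that $|u|\to\infty$ and $\nabla\tilde F(u)\to0$. By \eqref{gradient}, the differences $u_{i+1}-u_{i-1}$ are bounded, so every pair tends to infinity. Then \eqref{gradient} gives $u_{i+1}-u_{i-1}\to0$ for $1\le i\le kp-1$. Thus the distance from $u$ to the space of $2$-periodic sequences tends to zero. That space is the kernel of the quadratic part, so the quadratic part tends to zero. The same bound follows.
\end{proof}

\subsection{The product}
Let $\Delta$ be a linear subspace of codimension $d$ of a Euclidean space, and let $(A,A')$ be a pair of open sets. Intersection with $\Delta$ is the map
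$$H_*(A,A')\to H_{*-d}(A\cap\Delta,A'\cap\Delta)$$
that is Poincar\'e dual to restriction of compactly supported cohomology. It is compatible with inclusions, connecting homomorphisms, cross products and repeated intersection. It is also homotopy invariant in the following sense. Let $\Delta_\tau$ be a smooth family of subspaces, and let $\Theta$ be a continuous map sending every $(A\cap\Delta_\tau,A'\cap\Delta_\tau)$ into one fixed pair. Then intersection with $\Delta_\tau$ followed by $\Theta_*$ does not depend on $\tau$.

From now on we fix an integer $N\ge2$, and then a number $\sg>0$, such that
\begin{equation}\label{constants}
\frac{2C}{N}\le\ep_0,\qquad \sg<re_0,\qquad 2\sg\le\Big(\frac rN\Big)^2,\qquad J:=\frac C\sg\in\N .
\end{equation}

Identify $E_k^N$ with $E_{Nk}$ by concatenating the strings $(u_1,\dots,u_{kp})$. Let $F_{k,\ep}^{\oplus N}$ be the sum of the values of $F_{k,\ep}$ on the $N$ factors. It agrees with $F_{Nk,\ep}$ on the subspace
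$$\Delta=\{u^{(1)}_0=\cdots=u^{(N)}_0\},$$
which has codimension $n(N-1)$. Suppose that $\ep'=\ep+\sg/N\le\ep_0$. Since $F_{Nk,\ep'}\le F_{Nk,\ep}$, intersection with $\Delta$ followed by inclusion defines maps
$$\Pi:\ H^{(a,b)}(F_{k,\ep}^{\oplus N})\longrightarrow H^{(a,b)}(F_{Nk,\ep})\longrightarrow H^{(a,b)}(F_{Nk,\ep'}).$$
They commute with changes of the window $(a,b)$ and with connecting homomorphisms. Concatenation on $\Delta$ does not change any pair. Hence $\Pi(x^{\times N})$ is inner whenever $x\in H^{(-\sg,0)}(F_{k,\ep})$ is inner.

\begin{pro}\label{key}
Assume that $F_{k,\ep}$ has no critical point with $\rho\le6r$ and value in $[t-\sg,t]$. Let $x\in H^{(-\sg,0)}(F_{k,\ep})$ be inner and let $w\in H^{(t-\sg,t)}(F_{k,\ep})$ be arbitrary. Then
$$\Pi(x\times\cdots\times x\times w\times x\times\cdots\times x)=0\quad\text{in }H^{(t-\sg,t)}(F_{Nk,\ep'})$$
for every position of $w$ among the $N$ factors.
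\end{pro}

\begin{proof}
A cyclic permutation of the factors corresponds to a shift of $E_{Nk}$ that preserves $\Delta$ and $F_{Nk,\ep'}$. So we may assume that $w$ is the last factor. We write $F$ for each of the functions $F_{l,\ep}$.

Let $G_j(\lambda)\subset E_l$ be the open set of sequences for which at least $j$ of the $l$ marked pairs lie outside $V_\lambda$. Put
$$A_j(\lambda)=\big(G_j(\lambda)\cap\{F<t\}\big)\cup\{F<t-\sg\}.$$
We will show that $w$ is carried by $G_1(5r)$, and that each multiplication by $x$ raises $j$ by one at the price of lowering $\lambda$ by $r/N$.

\medskip
{\bf Claim 1.} {\it The class $w$ is carried by $G_1(5r)$.}
\medskip

Push a representative along the negative gradient flow. Consider a trajectory that starts in $\{F<t\}$ and ends in $\{F\ge t-\sg,\ \rho\le5r\}$. Along it $F$ drops by less than $\sg<re_0$, so it stays in $\{\rho\le6r\}$ by Lemma \ref{crossing}(i). Its duration is then bounded by Lemma \ref{crossing}(iii). After a longer time the representative lies in $A_1(5r)$. This proves Claim 1.

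\medskip
For $w'\in H^{(t-\sg,t)}(F_{l,\ep})$, define $x\cdot w'\in H^{(t-\sg,t)}(F_{k+l,\ep})$ by intersecting $x\times w'$ with $\{(v,u)\in E_k\times E_l\,|\,v_0=u_0\}$ and concatenating.

\medskip
{\bf Claim 2.} {\it If $w'$ is carried by $G_j(\lambda)$, where $j\ge1$ and $\lambda\ge4r$, then $x\cdot w'$ is carried by $G_{j+1}(\lambda-r/N)$.}
\medskip

We vary the place where $v$ is inserted into $u$. For $1\le i\le lp$ and $0\le\tau\le1$, put $d_i=u_i-v_i$ and
\begin{align*}
\Theta_i(v,u)&=(u_1,\dots,u_{i-1},\ v_i,\dots,v_{i+kp-1},\ u_i,\dots,u_{lp})\in E_{k+l},\\
\Delta_{i,\tau}&=\{(v,u)\,|\,(1-\tau)d_{i-1}=(-1)^i\tau d_i\},
\end{align*}
where also $d_0=u_0-v_0$. The data $(\Theta_1,\Delta_{1,0})$ define $x\cdot w'$. Moreover $\Delta_{i,1}=\Delta_{i+1,0}=\{u_i=v_i\}$, and $\Theta_i=\Theta_{i+1}$ on this subspace. So all these data form one continuous family.

The map $\Theta_i$ replaces the pairs $(u_{i-1},u_i)$ and $(v_{i-1},v_i)$ by $(u_{i-1},v_i)$ and $(v_{i-1},u_i)$. It keeps all other pairs, and it preserves positions modulo $p$. Therefore
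$$F(\Theta_i(v,u))-F(v)-F(u)=-\big\langle d_{i-1},((-1)^iI+B)d_i\big\rangle,$$
where $B$ is an average of $\partial_1\partial_2f_i$, so that $\|B\|\le1/2$. On $\Delta_{i,\tau}$, one of the vectors $d_{i-1}$ and $(-1)^id_i$ is a non-negative multiple of the other. We obtain a form of Aubry's crossing inequality \cite{ALD83}:
\begin{equation}\label{aubry}
F(\Theta_i(v,u))\le F(v)+F(u)-\tfrac12|d_{i-1}||d_i|\qquad\text{on }\Delta_{i,\tau}.
\end{equation}

Let $\lambda'=\lambda-r/N$, $Y=\{\rho<2r,\ F<0\}\subset E_k$ and $Y'=Y\cap\{F<-\sg\}$. We check that, for every $s\ge1$,
\begin{equation}\label{preserve}
\Theta_i\big((Y\times A_s(\lambda))\cap\Delta_{i,\tau}\big)\subset A_s(\lambda').
\end{equation}
By \eqref{aubry} the image of $(v,u)$ lies in $\{F<t\}$. It lies in $\{F<t-\sg\}$ if $F(u)<t-\sg$, or if $v\in Y'$, or if $|d_{i-1}||d_i|\ge2\sg$. In the remaining case $u\in G_s(\lambda)$, and $\min\{|d_{i-1}|,|d_i|\}<r/N$ by \eqref{constants}. Then one of the two new pairs is within $r/N$ of $(u_{i-1},u_i)$, and all other pairs of $u$ survive. So the image lies in $G_s(\lambda')$, which proves \eqref{preserve}.

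Lift $x$ to $H_*(Y,Y')$. By \eqref{preserve}, each $(\Theta_i,\Delta_{i,\tau})$ defines a map
\begin{equation}\label{graded}
H_*(A_j(\lambda),A_{j+1}(\lambda))\longrightarrow H_*(A_j(\lambda'),A_{j+1}(\lambda')),
\end{equation}
with a shift of degree. By homotopy invariance, this map does not depend on $(i,\tau)$. We show that it is zero.

For a set $I$ of $j$ marked positions, let $O_I$ be the open set of all $u$ with $F(u)<t$ whose pairs at the positions in $I$ lie outside $V_\lambda$. These sets and $A_{j+1}(\lambda)$ cover $A_j(\lambda)$, and $O_I\cap O_{I'}\subset A_{j+1}(\lambda)$ for $I\ne I'$. By excision, the source of \eqref{graded} is
$$\bigoplus_IH_*(O_I,O_I\cap A_{j+1}(\lambda)).$$
On the summand indexed by $I$, compute \eqref{graded} with some $i\in I$ and $\tau=1/2$. For $(v,u)\in(Y\times O_I)\cap\Delta_{i,1/2}$, the $i$-th pairs of $v$ and $u$ are more than $2r$ apart, and $|d_{i-1}|=|d_i|$. Hence $\frac12|d_{i-1}||d_i|>r^2>\sg$. By \eqref{aubry} the image lies in $\{F<t-\sg\}$. So \eqref{graded} vanishes on each summand.

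Now $w'$ comes from $H_*(A_j(\lambda),\{F<t-\sg\})$. Hence $x\cdot w'$ comes from a class in $H_*(A_j(\lambda'),\{F<t-\sg\})$ that becomes zero relative to $A_{j+1}(\lambda')$. The exact sequence of the triple proves Claim 2.

\medskip
The first arrow in the definition of $\Pi$ sends $x\times\cdots\times x\times w$ to $x\cdot(x\cdots(x\cdot w))$. By Claim 1 and $N-1$ applications of Claim 2, this class is carried by $G_N(4r)$. On that set $\chi=1$ at $N$ or more marked pairs, so $F_{Nk,\ep'}\le F_{Nk,\ep}-\sg$. Therefore the second arrow sends the class to zero.
\end{proof}

\section{Maslov-type index and powers of the fixed point}

In this section $0$ is a positively non-resonant elliptic fixed point, and we take $\theta_j\in(0,2\pi)$. Each $\theta_j/2\pi$ is irrational, so all the critical points $o_k$ are non-degenerate. Let $m^-(k)$ be the Morse index of $o_k$, and let $m^+(k)=nkp-m^-(k)$ be its coindex. Let $\Phi$ be the linearization, along the orbit of $0$, of the isotopy obtained by turning on $f_2,\dots,f_{2m}$ successively. We denote the Maslov-type (Conley--Zehnder) index by $\mu$, and we use two known formulas.

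\begin{pro}\label{index}
{\rm(i) (cf.\ \cite{RS93,Maz16})} There is a sign $\varsigma=\pm1$, depending only on conventions, such that $m^-(k)=nkp/2+\varsigma\mu(\Phi^k)$ for all $k$.

{\rm(ii) (cf.\ Theorem 8.3.1 of \cite{L02})} There holds
$$\mu(\Phi^k)=k(\mu(\Phi)-n)+2\sum_{j=1}^n\left\lceil\frac{k\theta_j}{2\pi}\right\rceil-n .$$
\end{pro}

Put $M=N^{2J}$. We call $q\in\N$ {\it admissible} if $q>C+\sg$ and
\begin{equation}\label{admissible}
\frac{\varsigma q\theta_j}{2\pi}\in\Big(0,\frac1M\Big)+\Z\qquad\text{for }j=1,\dots,n.
\end{equation}

\begin{lem}\label{primes}
There is $d\in\N$ such that $dP$ is admissible for a set of primes $P$ of positive relative density.
\end{lem}

\begin{proof}
Let $\alpha=\varsigma\theta/2\pi$ and $\Gamma=\{k\in\Z^n\,|\,\langle k,\alpha\rangle\in\Z\}$. Let $G$ be the closure of $\Z\alpha$ in $\R^n/\Z^n$. Its identity component $G_0$ has Lie algebra $\Gamma^\perp$.

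By \eqref{NR}, $\Gamma$ contains no non-zero vector with non-negative entries. The same is true of its real span, because a rational polyhedral cone is generated by rational vectors. By Gordan's theorem of the alternative, $\Gamma^\perp$ contains a vector with positive entries. So the open cube $(0,1/M)^n$ meets $G_0$.

Let $d=[G:G_0]$. Then $d\alpha$ generates a dense subgroup of the connected group $G_0$. Hence no non-trivial character of $G_0$ maps $d\alpha$ to a root of unity. By Vinogradov's theorem, the prime multiples of an irrational number are equidistributed modulo $1$. By Weyl's criterion, the points $Pd\alpha$ are therefore equidistributed in $G_0$.
\end{proof}

Fix an admissible $q$, and put
$$k_i=N^iq,\qquad \ep^{(i)}=\frac{i\sg}N,\qquad F^{(i)}=F_{k_i,\ep^{(i)}}\qquad(0\le i\le2J).$$
By \eqref{constants} we have $\ep^{(i)}\le\ep_0$. By Proposition \ref{index} and \eqref{admissible}, there is a number $a$ such that $m^-(lq)=la+n$ for $1\le l\le M$. Consequently
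\begin{equation}\label{additive}
m^+(k_{i+1})=Nm^+(k_i)+n(N-1)\qquad(0\le i<2J).
\end{equation}

Choose an open disc $D_i\subset\{\rho<r\}$ centered at $o_{k_i}$ and parallel to a maximal positive subspace of the Hessian. Take it so small that $F^{(i)}+k_i\eta$ is bounded below on $D_i$ by a positive multiple of $|u-o_{k_i}|^2$. For small $\eta$, the set $D_i\cap\{F^{(i)}<0\}$ is then a closed submanifold of $\{F^{(i)}<0\}$, disjoint from $\{F^{(i)}<-k_i\eta\}$. We also require $Mq\eta<\sg$. The intersection number with $D_i$ defines
$$\iota_i:H^{(-\sg,0)}(F^{(i)})\to\Z/2\Z .$$\begin{lem}\label{power}
If $\eta$ is sufficiently small, then $\iota_{i+1}(\Pi(x^{\times N}))=\iota_i(x)$ for all $0\le i<2J$ and all $x\in H^{(-\sg,0)}(F^{(i)})$.
\end{lem}

\begin{proof}
Put $\hat F=(F^{(i)})^{\oplus N}$. The concatenation of $N$ copies of $o_{k_i}$ is $o_{k_{i+1}}\in\Delta$. Near this point the terms with $\chi$ vanish, so $\hat F=F^{(i+1)}$ on $\Delta$. Hence the Hessian of $\hat F$ is positive definite along $D_{i+1}\cap\Delta$, and
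$$Nm^+(k_i)\ \ge\ \dim(D_{i+1}\cap\Delta)\ \ge\ m^+(k_{i+1})-n(N-1).$$
By \eqref{additive} both inequalities are equalities. So $D_{i+1}$ is transverse to $\Delta$, and $D_{i+1}\cap\Delta$ is parallel to a maximal positive subspace for $\hat F$. By transversality, $\iota_{i+1}(\Pi(x^{\times N}))$ is the intersection number of $x^{\times N}$ with $D_{i+1}\cap\Delta$.

The maximal positive subspaces of a non-degenerate quadratic form constitute a connected manifold. Join the subspace just found to the one parallel to $D_i^N$ by a smooth path. On discs of a fixed small radius in these subspaces, $\hat F+k_{i+1}\eta$ has a uniform positive quadratic lower bound. For small $\eta$, these discs therefore give a proper isotopy of closed submanifolds of $\{\hat F<0\}$ avoiding $\{\hat F<-\sg\}$. So the intersection number equals that of $x^{\times N}$ with $D_i^N$, which is $\iota_i(x)^N=\iota_i(x)$. Only finitely many conditions on $\eta$ have been imposed.
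\end{proof}

\section{Proofs of Main Theorems}

\subsection{Proof of Theorem \ref{periodic}}
We first prove a more precise statement. Recall that $C$, $\sg$, $N$ and $M$ do not depend on $q$.

\begin{pro}\label{existence}
For every admissible $q$ there are a divisor $l$ of $M$ and a fixed point $z\in S$ of $\vf^{lq}$ such that $0<|\mathcal A_{lq}(z)|\le C+\sg$.
\end{pro}

\begin{proof}
Suppose that this fails for some admissible $q$, and choose $\eta$ as in Section 3. Since $0<k_i\eta<\sg$, Lemma \ref{crossing}(ii) gives the following.

\medskip
{\bf (F)} {\it For $0\le i\le2J$, every critical point of $F^{(i)}$ with $\rho\le6r$ and value in $[-C-\sg,C]$ has value $-k_i\eta\in(-\sg,0)$.}
\medskip

Thus, for $i<2J$, Proposition \ref{key} applies to every window of length $\sg$ inside $[-C-\sg,-\sg]$ or $[0,C]$.

For $b\ge\sg$, call $X\in H^{(-b,0)}(F^{(i)})$ a {\it distinguished class of depth $b$} if its image $x$ in $H^{(-\sg,0)}(F^{(i)})$ is inner and $\iota_i(x)=1$. In that case, by Lemma \ref{power}, $\Pi(X^{\times N})$ is a distinguished class of depth $b$ for $F^{(i+1)}$.

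\medskip
{\bf Claim 1.} {\it The function $F^{(0)}$ has a distinguished class of depth $\sg$.}
\medskip

Take a small closed disc $D^-\subset\{\rho<r\}$ centered at $o_q$ and parallel to a maximal negative subspace of the Hessian. Then $F^{(0)}\le-q\eta$ on $D^-$, and $F^{(0)}\le-q\eta-\delta$ on $\partial D^-$ for some $\delta>0$. The disc meets $D_0$ only at $o_q$, transversally.

Push $D^-$ along the negative gradient flow. Its boundary never meets $D_0$. By Lemma \ref{crossing}(i), its points remain in $\{\rho<2r\}$ as long as $F^{(0)}\ge-\sg$. By (F) and Lemma \ref{crossing}(iii), its boundary enters $\{F^{(0)}<-\sg\}$ in bounded time. The resulting relative cycle proves Claim 1.

\medskip
{\bf Claim 2.} {\it Let $i<2J$ and $\sg\le b\le C$. If $F^{(i)}$ has a distinguished class of depth $b$, then $F^{(i+1)}$ has one of depth $b+\sg$.}
\medskip

Represent the given class $X$ by a chain $\xi$ in $\{F^{(i)}<0\}$ with $\partial\xi$ in $\{F^{(i)}<-b\}$. Let $w\in H^{(-b-\sg,-b)}(F^{(i)})$ be the class of $\partial\xi$. Consider the exact sequence
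$$H^{(-b-\sg,0)}\longrightarrow H^{(-b,0)}\stackrel{\partial}{\longrightarrow}H^{(-b-\sg,-b)} .$$
The Leibniz rule for the cross product of chains gives
$$\partial(X^{\times N})=\sum_{j=0}^{N-1}x^{\times j}\times w\times x^{\times(N-1-j)} .$$
By Proposition \ref{key}, $\Pi$ annihilates each term. So $\partial\,\Pi(X^{\times N})=0$, and $\Pi(X^{\times N})$ lifts to $H^{(-b-\sg,0)}(F^{(i+1)})$. Any lift is distinguished. This proves Claim 2.

\medskip
{\bf Claim 3.} {\it Let $i<2J$ and $\sg\le\ell\le C$. Let $X$ be a distinguished class of depth $C+\sg$ whose image in $H^{(-\sg,\ell)}(F^{(i)})$ is zero. Then the image of $\Pi(X^{\times N})$ in $H^{(-\sg,\ell-\sg)}(F^{(i+1)})$ is zero.}
\medskip

Let $\xi$ represent $X$. By assumption $\xi=\partial\zeta+\xi'$, with $\zeta$ in $\{F^{(i)}<\ell\}$ and $\xi'$ in $\{F^{(i)}<-\sg\}$. Since $\ell-\sg\ge0$, the chain $\zeta$ defines a class $w\in H^{(\ell-\sg,\ell)}(F^{(i)})$. We have
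$$\partial\big(\zeta\times\xi^{\times(N-1)}\big)=\xi^{\times N}+\xi'\times\xi^{\times(N-1)}+\zeta\times\partial\big(\xi^{\times(N-1)}\big).$$
The second term lies below the level $-\sg$ of $(F^{(i)})^{\oplus N}$. The third lies below the level $\ell-C-\sg\le-\sg$. So the connecting homomorphism $H^{(\ell-\sg,\ell)}\to H^{(-\sg,\ell-\sg)}$ sends $w\times x^{\times(N-1)}$ to the image of $X^{\times N}$. Applying $\Pi$ and Proposition \ref{key} proves Claim 3.

\medskip
By Claim 1 and $J$ applications of Claim 2, $F^{(J)}$ has a distinguished class of depth $C+\sg$. Since $k_J>C+\sg$, Lemma \ref{vanishing} shows that its image in $H^{(-\sg,C)}(F^{(J)})$ is zero. Now apply Claim 3 with $\ell=C,C-\sg,\dots,\sg$. We obtain a distinguished class for $F^{(2J)}$ whose image in $H^{(-\sg,0)}(F^{(2J)})$ is zero. But $\iota_{2J}$ takes the value $1$ on this image, a contradiction.
\end{proof}

We now count the orbits. Let $d$ be as in Lemma \ref{primes}. If $\vf^{Md}$ has infinitely many fixed points in $S$, there is nothing to prove. Otherwise, since the action is homogeneous under iteration, there is $a_0>0$ such that each of these fixed points satisfies $\mathcal A_k(z)=0$ or $|\mathcal A_k(z)|\ge a_0k$ whenever $\vf^k(z)=z$.

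Let $P>Md$ be a large prime such that $q=dP$ is admissible, and let $z$ be given by Proposition \ref{existence}. By the previous paragraph, $z$ is not fixed by $\vf^{Md}$. Its minimal period divides $MdP$, so it equals $jP$ for a divisor $j$ of $Md$. Different primes therefore give different orbits. By Lemma \ref{primes} and the prime number theorem, at least $cT/\log T$ such primes satisfy $MdP\le T$ when $T$ is large. This proves Theorem \ref{periodic}.\hfill$\Box$

\subsection{Proof of Theorem \ref{hedgehog}}
The map $\vf$ restricts to a homeomorphism of the compact set $\Inv(\overline U)$ and fixes $0$. So $K$ is compact and $\vf(K)=K$.

Suppose that $K\cap\partial U=\emptyset$, and let $W\subset U$ be an open neighborhood of $K$. In a compact Hausdorff space, a connected component is the intersection of the open and closed sets containing it. Hence $\Inv(\overline U)$ has an open and closed subset $K'$ with $K\subset K'\subset W$. Choose a compact neighborhood $A\subset W$ of $K'$ disjoint from $\Inv(\overline U)\setminus K'$. Then
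$$0\in\Inv(A)\subset K'\subset{\rm int}\,A .$$
So $\Inv(A)$ is an isolated invariant set. By Theorem \ref{periodic} it contains infinitely many periodic orbits, and they all lie in $W$.\hfill$\Box$

\subsection{Proof of Theorem \ref{char}}
Take a local center manifold of the Poincar\'e map of $x$, of class $C^s$ with $s$ large. Its tangent space at the fixed point is the symplectic subspace carrying $R(\theta_1)\dm\cdots\dm R(\theta_n)$, so it is symplectic near that point. In Darboux coordinates, the restricted Poincar\'e map is a $C^3$ symplectic embedding of a small ball with a positively non-resonant elliptic fixed point.

Apply Theorem \ref{hedgehog} to a ball $U$ so small that the characteristic arcs from $\overline U$ to their first return lie in the given neighborhood of $x$. Distinct periodic orbits in $\overline U$ give distinct simple closed characteristics in that neighborhood. The arcs starting from a hedgehog form a compact connected invariant set that properly contains $x$.\hfill$\Box$

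\medskip
We close with the examples announced in the introduction.

\begin{exa}\label{example}
(i) The following is a variant of an example of Moser \cite{M76}. On $T^*\R^2$, consider the Hamiltonian system $\dot x=|y|^2y$, $\dot y=|x|^2x$. Near the origin, compose its time-one map with $(x,y)\mapsto(R(\theta)x,R(\theta)y)$, where $\theta/2\pi$ is irrational. The derivative at $0$ is symplectically conjugate to $R(\theta)\dm R(-\theta)$. The function $\langle x,y\rangle$ is invariant under the rotation and has derivative $|x|^4+|y|^4$ along the flow. Hence $\Inv(\overline U)=\{0\}$ for every small $U$, and the conclusions of Theorems \ref{hedgehog} and \ref{periodic} fail.

(ii) Let $V:\R\to\R$ be smooth, with $V''$ bounded and $V(s)\to\mp\infty$ as $s\to\pm\infty$. Suppose that its only critical points are a local minimum at $0$ with $V''(0)=1$ and a non-degenerate local maximum. Let $\vf$ be the time-one map of the Hamiltonian $\sum_j\theta_j(y_j^2/2+V(x_j))$, with $\theta$ non-resonant. The bounded orbits fill the product of $n$ compact regions enclosed by homoclinic loops. If $U$ is a large ball, then $K$ is this product and does not meet $\partial U$.
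\end{exa}

\end{document}
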